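\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\bA{\mathbf A}\def\bC{\mathbf C}\def\bP{\mathbf P}
\def\bQ{\mathbf Q}\def\bZ{\mathbf Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cX{\mathcal X}
\def\g{\mathfrak g}
\def\bw#1{{\textstyle\bigwedge^{#1}}}
\def\CG{\mathrm{CG}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
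\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The universal K3 surface of genus 34]{Special Debarre--Voisin fourfolds
and the universal K3 surface of genus 34}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal K3 surface of genus $34$ is a rational variety. In
particular, the moduli space of polarized K3 surfaces of degree $66$ is
unirational. The Hilbert square of a general such surface is a Debarre--Voisin
fourfold, and we show that a point of the surface singles out a pencil of
trivectors whose fourfolds are again of this kind. The pencil degenerates to
the $G_2\times\mathrm{SL}_3$-invariant trivector, and the limit is a pointed K3
surface with Picard lattice of discriminant $97$. We parametrize these limits
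by determinantal equations on Fano threefolds of genus $12$.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about K3 surfaces asks for the genera $g$ in which the general
polarized surface can be written down with free parameters, that is, for which
the $19$-dimensional moduli space $\cF_g$ is unirational. Mukai's projective
models settle this for $g\le 13$ and $g=16,18,20$. Using special cubic
fourfolds, Nuer \cite{nuer} added $g=14$. Farkas and Verra then showed that the
moduli space $\cF_{g,1}$ of pointed surfaces is rational for $g=14$ and
unirational for $g=22$ \cite{fv14,fv22}. We refer to \cite[Section~7]{hs} for a
survey, and to \cite{meng} for recent models in genus $21$. We know of no
unirationality theorem in the literature for $g>22$. In the other direction,
Gritsenko, Hulek, and Sankaran \cite{ghs} proved that $\cF_g$ has non-negative
Kodaira dimension for $g=41$ and for all $g\ge 49$.

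In this paper, we reach genus $34$ through the Debarre--Voisin construction
\cite{dv}. A trivector $\sigma\in\bw3V_{10}^\vee$ defines the scheme
\[
X_6^\sigma\coloneqq\{[U_6]\in\Gr(6,V_{10})\mid \sigma|_{U_6}=0\}.
\]
When it is smooth of dimension $4$, it is a hyperk\"ahler fourfold of
$\mathrm{K3}^{[2]}$-type, whose Pl\"ucker class $H$ has square $22$ and
divisibility $2$. Song \cite{song} studied the fourfold attached to a
$\mathrm{PSL}(2,\mathbf F_{11})$-invariant trivector, and deduced that every
non-empty Heegner divisor $\cD_d$ with $d\ge24$ contains periods of smooth
Debarre--Voisin fourfolds. This raises the problem of describing the trivectors
along these divisors. We solve it for $\cD_{66}$, whose general member is
$(S^{[2]},2L-11\delta)$ with $(S,L)\in\cF_{34}$.

Our description involves the lattice
\[
\Lambda\coloneqq\bZ h\oplus\bZ d,\qquad h^2=22,\quad h\cdot d=3,\quad d^2=-4,
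\]
of determinant $-97$. Let $\cF_\Lambda$ be the $18$-dimensional moduli space of
$\Lambda$-polarized K3 surfaces, and let $\cF_{\Lambda,1}$ be its pointed
version.

\begin{theorem}\label{thm:main}
The moduli space $\cF_{34,1}$ is rational. Hence $\cF_{34}$ and the Heegner
divisor $\cD_{66}$ are unirational. More precisely:
\begin{enumerate}
\item (Proposition~\ref{prop:rational}) The variety $\cF_{\Lambda,1}$ is
rational.
\item (Propositions~\ref{prop:lift} and~\ref{prop:smoothing}) A general point
of $\cF_{\Lambda,1}$ determines a rational curve of degree $11$ in
$\Gr(6,V_{10})$ and a pencil of trivectors vanishing on it. For a general
member $\sigma$ of the pencil, $X_6^\sigma$ is the Hilbert square of a K3
surface of genus $34$, and the curve is a fiber of the Hilbert--Chow morphism.
\item (Proposition~\ref{prop:birational}) This construction gives a birational
map $\cF_{\Lambda,1}\times\bA^1\dashrightarrow\cF_{34,1}$.
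\end{enumerate}
\end{theorem}

We do not decide whether $\cF_{34}$ itself is rational.

The idea of replacing a point of a K3 surface by a rational curve in its
Hilbert square is due to Farkas and Verra, who parametrize the resulting
scrolls in $\bP^5$. Instead of parametrizing our curves directly, we degenerate
the fourfold while keeping the curve fixed. The degeneration is the one by
which Debarre, Han, O'Grady, and Voisin \cite{dhov} described the
Hassett--Looijenga--Shah divisor $\cD_{18}$. Proposition~\ref{prop:XW} and the
first part of the proof of Proposition~\ref{prop:smoothing} follow their
analysis, which we redo because our K3 surfaces are special. The new point is
that the rational curves of the limit lift, by linear algebra alone, to a whole
pencil of trivectors.

\subsection*{Notation}
We work over $\bC$. For a K3 surface $S$, we write
$H^2(S^{[2]},\bZ)=H^2(S,\bZ)\oplus\bZ\delta$, where $2\delta$ is the class of
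the exceptional divisor, and we write $q$ for the Beauville--Bogomolov--Fujiki
form. For $x\in S$, the line $R_x\subset S^{[2]}$ parametrizes the subschemes
supported at $x$. It satisfies $\alpha\cdot R_x=\frac12q(\alpha,\delta)$ for
all classes $\alpha$. Thus the pair $(S^{[2]},R_x)$ determines $\delta$, hence
the exceptional divisor with its ruling, and hence $(S,x)$. We use freely that
$\Aut(S^{[2]})$ acts faithfully on $H^2$, and that a Hodge isometry between
Hilbert squares taking an ample class to an ample class comes from an
isomorphism (see \cite{debarre}). Quotients by algebraic groups are understood
birationally.

\section{The special K3 surfaces}
A point of $\cF_\Lambda$ is a K3 surface $S$ with an embedding
$\Lambda\hookrightarrow\Pic(S)$ for which $h$ is ample. The embedding is
primitive because $97$ is square-free, and $\cF_\Lambda$ is irreducible because
$\Lambda^\perp$ contains a hyperbolic plane \cite{dolgachev}. For $S$ very
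general, $\Pic(S)=\Lambda$ and the only Hodge isometries of the transcendental
lattice are $\pm1$. As $-1$ is non-trivial on the discriminant group, no
non-trivial automorphism of $S$ fixes $\Lambda$ pointwise.

We will use the classes
\[
L\coloneqq13h-22d,\quad M\coloneqq3h-5d,\qquad
L_0\coloneqq h+2d,\quad C_0\coloneqq h+d.
\]
Their $h$-degrees are $220$, $51$, $28$, and $25$. Both $(L,M)$ and $(L_0,C_0)$
are bases of $\Lambda$, with Gram matrices
\[
\begin{pmatrix}66&25\\25&8\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}18&23\\23&24\end{pmatrix}.
\]

\begin{lemma}\label{lemma:lattice}
Let $S\in\cF_\Lambda$ with $\Pic(S)=\Lambda$.
\begin{enumerate}
\item Every non-zero effective divisor has $h$-degree at least $19$. In
particular, neither $L_0$ nor $C_0$ is a sum of two non-zero effective classes.
\item The classes $L$, $M$, $L_0$ are ample, and $(S,L_0)$ contains no lines or
conics.
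\end{enumerate}
\end{lemma}
\begin{proof}
A class $\xi=ah+bd$ satisfies
\[
(h\cdot\xi)^2=22\xi^2+97b^2\quad\text{and}\quad h\cdot\xi\equiv3b\pmod{22}.
\]
An irreducible curve has $\xi^2\ge-2$. Statement (1) follows by considering the
cases $b=0$, $|b|=1$, and $|b|\ge2$.

If $\xi^2=-2$, then $|b|\ge4$, since $-44$, $53$, $344$, $829$ are not squares.
So $(h\cdot\xi)^2\ge1508$. Let $P$ be one of $L,M,L_0$, and put $p=P^2$ and
$k=h\cdot P$. If $P$ is not ample, some $(-2)$-curve $\xi$ has
$s\coloneqq h\cdot\xi>0$ and $t\coloneqq P\cdot\xi\le0$. The Gram determinant
of $h,P,\xi$ vanishes, which reads
\[
ps^2-2kst+22t^2=2(k^2-22p).
\]
Hence $s^2\le2(k^2-22p)/p<1423$, a contradiction. Finally, $97$ divides
$(L_0\cdot\xi)^2+36$ for every $(-2)$-class, so $L_0\cdot\xi\ne1,2$.
\end{proof}

We will combine the lemma with the following standard observation.
\begin{equation}\label{eq:gg}\tag{$*$}
\parbox{0.85\textwidth}{On a K3 surface, a non-zero torsion-free sheaf that is
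generically generated by its sections and has no non-zero map to $\cO$ has a
non-zero effective first Chern class.}
\end{equation}
Indeed, its determinant has a non-zero section, and if the determinant were
trivial, the double dual of the sheaf would be trivial.

Next, we recall Mukai's model in genus $10$ \cite{mukai88}. Fix a trivector
$\gamma\in\bw3V_7^\vee$ in the open orbit. Its stabilizer in $\GL(V_7)$ is
$G_2\times\mu_3$. The kernel $\g$ of $\gamma\colon\bw2V_7\to V_7^\vee$ is the
adjoint representation, and there is a decomposition of $G_2$-modules
\begin{equation}\label{eq:decomposition}
\bw2V_7^\vee=\{\gamma(v,-,-)\mid v\in V_7\}\oplus\g^\vee.
\end{equation}
The scheme $\Sigma\coloneqq\Gr(2,V_7)\cap\bP(\g)$ is a homogeneous Fano
fivefold of index $3$ and degree $18$. For a three-dimensional subspace
$W\subset\g^\vee$, put
\[
S_W\coloneqq\Sigma\cap\bP(W^\perp).
\]
When $S_W$ is a smooth surface, it is a K3 surface of genus $10$, and as a
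polarized surface it determines $W$ up to the action of $G_2$
\cite[Theorem~0.2]{mukai88}. Let $\cG$ be the dual tautological bundle of rank
$2$. On $S_W$ it has $c_2=6$, and the Koszul complex and Bott's theorem give
$H^0(S_W,\cG)=V_7^\vee$ and $H^0(S_W,\cG^\vee)=0$.

Mukai announced that his models apply to all Brill--Noether general K3
surfaces. This statement is listed among the open questions in \cite{bkm}, so
we prove directly the two cases that we need.

\begin{proposition}\label{prop:models}
Let $S\in\cF_\Lambda$ be general.
\begin{enumerate}
\item The polarized surface $(S,L_0)$ is isomorphic to some $S_W$.
\item The polarized surface $(S,h)$ is a hyperplane section of a smooth prime
Fano threefold $Y$ of genus $12$, which is general in its moduli space.
\item The class $M$ embeds $S$ as a complete intersection of three quadrics in
$\bP^5$. For $x\in S$ general, no quadric containing $S$ contains the tangent
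plane at $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $S_W$ be smooth. We have $T_\Sigma(-i)=\Omega_\Sigma^4(3-i)$. The group
$H^{1+i}(T_\Sigma(-i))$ vanishes for $i=0$ by rigidity and for $i=1,2$ by
Nakano's theorem, and it is one-dimensional for $i=3$. So
$h^1(T_\Sigma|_{S_W})\le1$, and by the normal sequence the family of linear
sections is versal among polarized surfaces. Since $\cF_\Lambda$ is
irreducible, it suffices to find one smooth $S_W$ with a divisor class of
square $d^2=-4$ and degree $L_0\cdot d=-5$.

Let $u\in V_7$ be a non-zero vector, isotropic for the invariant quadratic
form. The kernel $A_u$ of $\gamma(u,-,-)$ has dimension $3$, and the planes
between $\bC u$ and $A_u$ form a line $m\subset\Sigma$. Choose a general triple
$(u,v,v')$ with $v,v'\in V_7^\vee$ vanishing on $u$. Then $(v,v')$ is a general
pair of sections of the globally generated bundle $\cG$. So their common zero
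locus is a curve, outside of which the hyperplane section
$D=\{v\wedge v'=0\}$ is smooth. The line $m$ lies in $D$, and it avoids this
curve because $v,v'$ are independent on $A_u/\bC u$.

Two general hyperplanes through $m$ cut out a smooth surface on $D$ that avoids
the same curve. Away from $m$ this is Bertini's theorem. Along $m$, two general
sections of the globally generated rank-$3$ bundle $N_{m/D}^\vee(1)$ are
everywhere independent. On this surface, $v$ and $v'$ generate a line subbundle
of $\cG$. Its class $e$ satisfies $e^2=0$ and $e\cdot m=1$, and $e$ has degree
$c_2(\cG)=6$. The class $m-e$ is the one we want.

(2) By \cite{beauville04}, the forgetful map from pairs $(Y,S)$, with $S$ a
smooth hyperplane section of $Y$, to polarized K3 surfaces is smooth. So it
suffices to find one pair such that $S$ contains a line and a conic that are
disjoint, since their sum has degree $3$ and square $-4$. The generality of $Y$
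will follow: the hypersurface of pairs along which this class remains algebraic
contains no fiber of $(Y,S)\mapsto Y$, by the Noether--Lefschetz theorem.

Take a line $m\subset Y$ and a smooth hyperplane section $S_1\supset m$. After
deforming the pair, we may assume that $\Pic(S_1)$ has rank $2$. The lattice
$\langle h,m\rangle$ has determinant $-45$, so $S_1$ has no isotropic classes.
Let $\widetilde Y$ be the blow-up of $Y$ along $m$. The system
$|{-K_{\widetilde Y}}|$ is base-point-free of degree $18$, and its morphism
contracts only finitely many curves \cite[Section~4.3]{ip}. By
\cite{saintdonat}, the section ring of $(S_1,h-m)$ is generated in degree one
with quadratic relations. By Kawamata--Viehweg vanishing, this ring is the
quotient of the anticanonical ring of $\widetilde Y$ by a linear form. So the
anticanonical model $\overline Y\subset\bP^{11}$ is an intersection of
quadrics.

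The threefold $Y$ is covered by conics \cite[Chapter~4]{ip}. A general member
$C$ of a covering family is free, so it avoids $m$ and the contracted curves.
Its image in $\overline Y$ is a conic. The plane of this conic is not contained
in $\overline Y$, since otherwise $\overline Y$ would be covered by planes and
its K3 sections by lines. Hence $C$ is cut out scheme-theoretically by linear
forms, and a general $\widetilde S\in|{-K_{\widetilde Y}}|$ containing $C$ is
smooth. It meets the exceptional divisor in a smooth curve of degree one over
$m$, which must be a section. So $\widetilde S$ maps isomorphically onto a
hyperplane section of $Y$ containing $m$ and $C$.

(3) The lattice $\Lambda$ has no isotropic classes and $M$ is primitive, so the
first assertion follows from \cite{saintdonat}. These surfaces form a divisor
among smooth intersections of three quadrics. It is thus enough to show that
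the second assertion fails only in codimension at least $2$.

Consider triples $(S,x,y)$, where $S$ is any smooth intersection of three
quadrics and the tangent planes at $x$ and $y$ are disjoint. Every $S$ occurs,
by Terracini's lemma and Severi's theorem on the Veronese surface. Fix the two
pointed planes. The three quadrics restrict on them to two triples of binary
quadratic forms, and these triples can be chosen arbitrarily and independently.
So the condition that both triples be linearly dependent has codimension $2$.
\end{proof}

\section{The Fano threefold of genus 12}
Let $Y$ be a general prime Fano threefold of genus $12$. We recall the
following results of Mukai, Schreyer, Kuznetsov, and Faenzi
\cite{schreyer,kuznetsov,faenzi}.
\begin{itemize}
\item The threefold $Y\subset\Gr(3,7)$ is the zero locus of a general net $N$
of skew forms. We write $E_3$ for the tautological subbundle and $E_4$ for the
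dual of the quotient bundle.
\item It is also the variety of (possibly degenerate) twisted cubics in $\bP^3$
whose equations are annihilated by a net of dual quadrics. This identifies its
moduli space birationally with that of nets of quadrics. Here $E_3$ is the
bundle of quadratic equations. We write $E_2$ for the rank-$2$ bundle of linear
syzygies; the universal $2\times3$ matrix identifies $\Hom(E_2,E_3)$ with the
space $\bC^4$ underlying $\bP^3$.
\item The sequence $(E_2,E_3,E_4,\cO_Y)$ is a full strong exceptional
collection. Each $E_i^\vee$ is globally generated with $c_1=h$. We have
$h^0(E_2^\vee)=8$, $h^0(E_3^\vee)=7$, $\Hom(E_3,E_4)=N$, and
$\dim\Hom(E_2,E_4)=8$.
\end{itemize}
Moreover, $Y$ has no non-trivial automorphisms \cite[Theorem~A.1]{dedieu}, and
neither has the net of quadrics.

Let $S\subset Y$ be a smooth hyperplane section. For $i=2,3$, the restriction
sequence and Serre duality give $H^0(S,E_i)=0$ and
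$H^\bullet(S,E_i^\vee)=H^\bullet(Y,E_i^\vee)$. So the Mukai vectors of
$E_2^\vee|_S$ and $E_3^\vee|_S$ are $(2,h,6)$ and $(3,h,4)$. If
$\Pic(S)=\Lambda$, then by \eqref{eq:gg} and Lemma~\ref{lemma:lattice},
\begin{equation}\label{eq:19}
\text{every non-zero torsion-free quotient of $E_2^\vee|_S$ or $E_3^\vee|_S$
has degree $\ge19$.}
\end{equation}

\begin{proposition}\label{prop:resolution}
If $\Pic(S)=\Lambda$, there is a resolution, unique up to isomorphism,
\[
0\longrightarrow E_2\oplus E_3^{\oplus2}\stackrel\varphi\longrightarrow
E_4^{\oplus2}\longrightarrow\cO_S(d)\longrightarrow0.
\]
Moreover, $(S,h)$ determines the embedding $S\subset Y$ up to isomorphism.
\end{proposition}
\begin{proof}
Neither $d$ nor $-d$ is effective and $\chi(\cO_S(d))=0$, so
$H^\bullet(\cO_S(d))=0$. Each $E_i$ embeds in a trivial bundle, so also
$H^0(S,E_i(d))=0$.

We have $\chi(S,E_2^\vee(-d))=1$ and $H^2(S,E_2^\vee(-d))=0$, so there is a
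non-zero map $\cO_S(d)\to E_2^\vee|_S$. Its cokernel has degree $19$, so it is
torsion-free by \eqref{eq:19}. The class $h-2d$ has degree $16$ and is not
effective. Hence $h^0(E_2^\vee(-d))=1$ and $h^1(E_2^\vee(-d))=0$. By duality,
\[
\Ext^\bullet_Y(\cO_S(d),E_2)=H^{\bullet-1}(S,E_2^\vee(-d))=\bC[-1].
\]

Suppose there is a non-zero map $\cO_S(d)\to E_3^\vee|_S$. By \eqref{eq:19},
its cokernel $\cR$, of rank $2$ and degree $19$, is torsion-free and stable.
But its Mukai vector $(2,h-d,5)$ has square $-8<-2$, which is impossible
\cite{mukai87}. So $H^2(S,E_3(d))=0$. Since $\chi(S,E_3(d))=-2$, the
tautological sequence gives
\[
\Ext^\bullet_Y(E_4,\cO_S(d))=H^{\bullet+1}(S,E_3(d))=\bC^2.
\]

As the collection is full and strong, $\cO_S(d)$ is represented by a unique
minimal complex $P^\bullet$ of direct sums of $E_2,E_3,E_4,\cO_Y$. The three
computations above show, in turn, that $\cO_Y$ does not occur, that $E_2$
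occurs once, in degree $-1$, and that $E_4$ occurs twice, in degree $0$. Thus
\[
P^{-1}=E_2\oplus E_3^{\oplus a},\qquad P^0=E_3^{\oplus b}\oplus E_4^{\oplus2}.
\]
The other terms are sums of copies of $E_3$. By minimality, all differentials
entering or leaving them vanish, so these terms are zero. The torsion sheaf
$\cO_S(d)$ surjects onto the cokernel of a map $E_2\to E_3^{\oplus b}$, so
$b=0$. Comparing ranks gives $a=2$.

Finally, $E_3^\vee|_S$ is stable by \eqref{eq:19}, and its Mukai vector has
square $-2$. So it is determined by $(S,h)$ \cite{mukai87}, and its seven
sections recover $S\subset\Gr(3,7)$. Since
$H^0(Y,\bw2E_3^\vee(-h))=H^0(Y,E_3)=0$, a skew form that vanishes on $S$
vanishes on $Y$. Therefore $Y$ is the common zero locus of the skew forms
vanishing on $S$.
\end{proof}

\begin{proposition}\label{prop:rational}
The variety $\cF_{\Lambda,1}$ is rational.
\end{proposition}
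\begin{proof}
Let $T$ and $T'$ be two-dimensional vector spaces, and write
$\varphi=(\psi,\kappa)$ with
\[
\psi\colon E_2\to E_4\otimes T',\qquad\kappa\colon E_3\otimes T\to E_4\otimes T'.
\]
Whenever $\det\varphi$ defines a smooth surface $S$, the cokernel of $\varphi$
is a line bundle on $S$. Its Chern character does not depend on $\varphi$, so
it has degree $3$ and square $-4$. By Propositions~\ref{prop:models}
and~\ref{prop:resolution}, $\cF_{\Lambda,1}$ is birational to the irreducible
variety of triples $(Y,\varphi,x)$ with $S$ smooth and $x\in S$, taken up to
isomorphism.

For a general triple, $x$ is a general point of $Y$, because $S$ moves in $Y$.
So $x$ is a smooth twisted cubic. Also, $\kappa(x)$ is injective. Otherwise $S$
would be a component of the degeneracy locus of $\kappa$, whereas $(Y,\kappa)$
depends on only $6+5<18$ moduli. The kernel of $\varphi(x)$ therefore projects
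onto a line $p\subset E_{2,x}$. We may thus count quadruples $(Y,x,p,\varphi)$
subject to the condition
\begin{equation}\label{eq:incidence}
\psi(p)\subset\im\kappa(x).
\end{equation}
This imposes exactly two linear conditions on $\psi$. Indeed,
$\Hom(E_2,E_3)\otimes p\to E_{3,x}$ is onto, because any non-zero combination
of the two rows of the matrix of a smooth twisted cubic has independent
entries. The map $N\otimes E_{3,x}\to E_{4,x}$ is onto as well, because a
general net of skew forms on $\bC^7$ has no isotropic $4$-space. So the
quadruples with $\kappa(x)$ injective form an irreducible variety.

We first parametrize $(Y,x,p)$. The group $\PGL_4$ is transitive on the pairs
$(x,p)$, with stabilizer a Borel subgroup $B\subset\PGL_2$. The nets of
quadrics annihilating the equations of $x$ form a Grassmannian $\Gr(3,7)$. So
the function field of the space of triples $(Y,x,p)$ is
\[
K=\bC(\Gr(3,7))^B,
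\]
of transcendence degree $10$. The group $B$ acts on the open Schubert cell by
triangular affine transformations, so $K$ is purely transcendental over $\bC$
by Miyata's lemma \cite{miyata}. Moreover, $B$ acts generically freely and
lifts to $\GL_4$. Hence $Y$, $x$, $p$, and the bundles $E_i$ are all defined
over $K$.

It remains to parametrize $\varphi$ over $K$. Let
$\mathbf K=\Hom(T,N\otimes T')$ be the space of maps $\kappa$. The maps $\psi$
satisfying \eqref{eq:incidence}, modulo those that factor through $\kappa$,
form a vector bundle $\cV$ of rank $16-2-8=6$ on an open subset of $\mathbf K$.
We must divide $\cV$ by $\Gamma=\GL(T)\times\GL(T')$; the scalars of $E_2$ act
in the same way as the diagonal $\mathbf G_m\subset\Gamma$.

A general $\kappa$ is a stable Kronecker module, so $\Gamma/\mathbf G_m$ acts
generically freely on $\mathbf K$. The subgroup $\mathbf G_m$ acts with weight
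one on both $\cV$ and $T'$. Hence the bundle
$\mathcal Hom(T'^{\oplus3},\cV)$ descends to the generic point of
$\mathbf K/\Gamma$. A general section of it is a $\Gamma$-equivariant
isomorphism over an open set. So $\cV/\Gamma$ is birational to
$(\mathbf K\times T'^{\oplus3})/\Gamma$. Using the first two vectors as a basis
of $T'$, we identify this quotient birationally with
$\Gr(2,N^{\oplus2})\times\bA^2$, which is rational over $K$ of dimension $10$.
\end{proof}

\section{The Hilbert square and its rational curves}
\label{sec:hilbert}
The trivector $\gamma$ has no isotropic subspace of dimension $5$. Indeed, such
a subspace would make $\gamma$ unstable for the one-parameter subgroup with
weights $(-2,-2,-2,-2,-2,5,5)$, whereas the invariant of degree $7$ does not
vanish on $\gamma$.

Let $\CG\subset\Gr(4,V_7)$ be the zero locus of $\gamma$, known as the Cayley
Grassmannian. It is smooth of dimension $8$ since $\gamma$ is general. Let
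$\cU_4$ be its tautological bundle, and put $\cA\coloneqq V_7/\cU_4$. By the
previous remark, contraction with $\gamma$ gives an exact sequence of vector
bundles
\begin{equation}\label{eq:AB}
0\longrightarrow\cA\longrightarrow\bw2\cU_4^\vee\longrightarrow\cB^\vee
\longrightarrow0,\qquad\cB\coloneqq\bw2\cU_4\cap\g,
\end{equation}
where $\cA$ and $\cB$ have rank $3$. For a net $W\subset\g^\vee$, let $\cU_2$
be the tautological bundle on the plane $\Gr(2,W)$. The pairing between $W$ and
$\g$ gives a section of $\cU_2^\vee\otimes\cB^\vee$, and we denote its zero
scheme by
\[
X_W\subset\CG\times\Gr(2,W).
\]

\begin{proposition}\label{prop:XW}
Assume that $S'=S_W$ is a smooth surface without lines or conics. Let $L'$ be
its polarization and $2\delta'$ the exceptional class of $S'^{[2]}$. Then
$X_W\simeq S'^{[2]}$, and
\[
c_1(\cA)=L'-2\delta',\qquad c_1(W/\cU_2)=L'-3\delta'.
\]
In particular, $X_W$ is smooth of the expected dimension $4$.
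\end{proposition}
\begin{proof}
Let $Z\in S'^{[2]}$. The map $V_7^\vee\to H^0(Z,\cG)$ is onto. Otherwise $Z$
would lie in a plane $\Gr(2,V_3)$, and the line $\langle Z\rangle$ would lie in
$S'$. So $Z$ spans a subspace $U_4\subset V_7$. When $Z$ is reduced, $U_4$ is
the sum of two planes $P$ with $\gamma(P,P,-)=0$, so it is isotropic; by
continuity it is always isotropic.

The net $W$ vanishes on the line $\langle Z\rangle\subset\bP(\cB)$. It cannot
vanish on the whole plane $\bP(\cB)$, for this plane meets the quadric
$\Gr(2,U_4)$ in at least a conic. So the kernel of $W\to\cB^\vee$ is a plane
$U_2$, and we obtain a morphism $S'^{[2]}\to X_W$.

Conversely, on the scheme $X_W$, the map $W/\cU_2\to\cB^\vee$ vanishes nowhere,
for the same reason. It defines a family of lines in
$\bP(\cB)\cap\bP(W^\perp)$, none of which lies in $\Gr(2,\cU_4)$. Intersecting
with this quadric gives a flat family of subschemes of $S'$ of length $2$. The
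subbundle of rank $4$ that it spans is contained in $\cU_4$, hence equal to it.
So the two constructions are mutually inverse.

The bundle $\cU_4^\vee$ is the tautological bundle $\cG^{[2]}$, whose first
Chern class is $L'-2\delta'$. By \eqref{eq:AB}, we get
$c_1(\cB^\vee)=2(L'-2\delta')$. The last formula follows from the exact
sequence $0\to W/\cU_2\to\cB^\vee\to L'^{[2]}\to0$.
\end{proof}

For the rest of this section, $S\in\cF_\Lambda$ is very general. On
$X\coloneqq S^{[2]}$, we consider the classes
\[
H\coloneqq2L-11\delta,\qquad\ell\coloneqq M-2\delta.
\]
They satisfy $q(H)=22$, $q(\ell)=0$, $q(H,\ell)=6$, $H\cdot R_x=11$, and
$\ell\cdot R_x=2$.

\begin{lemma}\label{lemma:ample}
The class $H$ is ample.
\end{lemma}
\begin{proof}
The ample cone is a chamber of the positive cone for the hyperplanes orthogonal
to the classes of square $-2$, and to those of square $-10$ and divisibility
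$2$ (see \cite[Theorem~5.1]{debmacri}). The class $L-t\delta$ is ample for
small $t>0$. So if $H$ is not ample, such a class $\xi-b\delta$, with
$\xi\in\Lambda$ and $b>0$, is orthogonal to $L-t\delta$ for some
$0<t\le11/2$. This means that $0<\xi\cdot L\le11b$. Write $\xi=aL+kM$, and let
$-n$ be the square of $\xi-b\delta$. Then
\[
(\xi\cdot L)^2=97k^2+66(2b^2-n),\qquad\text{so}\qquad97k^2+11b^2\le66n.
\]
If $k=0$, then $a>0$ and $b\ge6a$.

For $n=2$, the inequality leaves only $|k|=b=1$, which gives
$(\xi\cdot L)^2=97$. For $n=10$, the integers $a$ and $k$ are even and $b$ is
odd. This leaves $|k|=2$ and $b\in\{1,3\}$, which give $(\xi\cdot L)^2=-140$
and $916$. None of these three numbers is a square.
\end{proof}

\begin{proposition}\label{prop:two}
There is a net $W$ as in Proposition~\ref{prop:XW} and an isomorphism
$X\simeq X_W$ under which $c_1(W/\cU_2)=\ell$ and $c_1(\cA)=H-\ell$.
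\end{proposition}
\begin{proof}
Consider the classes
\[
\delta'\coloneqq2(L-M)-7\delta,\quad L'\coloneqq6L-5M-23\delta,\quad
C'\coloneqq7(L-M)-24\delta.
\]
The class $\delta'$ has square $-2$ and divisibility $2$. So its orthogonal
complement in $H^2(X,\bZ)$ is unimodular, and is the Hodge structure of a K3
surface $S'$. The classes $L',C'$ are orthogonal to $\delta'$ and have the same
Gram matrix as $L_0,C_0$. They identify $\Pic(S')$ with $\Lambda$, and after
applying reflections and a sign we may assume that $S'\in\cF_\Lambda$. This
surface has the same transcendental lattice as $S$, so it is again very
general. By Proposition~\ref{prop:models} and Lemma~\ref{lemma:lattice}, we
have $(S',L')=S_W$, without lines or conics. One checks that
\begin{equation}\label{eq:classes}
H=2L'-5\delta',\qquad\ell=L'-3\delta',\qquad\delta=2C'-7\delta'.
\end{equation}
The class $2L'-5\delta'$ is ample on $S'^{[2]}$ by Proposition~\ref{prop:XW},
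and $H$ is ample on $X$ by Lemma~\ref{lemma:ample}. We conclude by the Torelli
theorem.
\end{proof}

We keep the notation $S',L',C',\delta'$ and regard the curves $R_x$ as curves
in $X_W=S'^{[2]}$. The next result is what will allow us to lift them.

\begin{proposition}\label{prop:splitting}
Let $x\in S$ be general, and put $R=R_x$.
\begin{enumerate}
\item The map $W\to H^0(R,W/\cU_2)=H^0(\cO_R(2))$ is bijective.
\item We have $\cA|_R\simeq\cO_R(3)^{\oplus3}$, and the multiplication map
\[
\mu\colon V_7^\vee\otimes H^0(\cO_R(2))\longrightarrow H^0(R,\cU_4^\vee(2))
\]
is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A section of $\ell=M-2\delta$ is a symmetric section of $M\boxtimes M$
vanishing on the diagonal. So $H^0(X,\ell)$ embeds in the net of quadrics
containing $S\subset\bP^5$. Conversely, restricting such a quadric to the
secant lines gives a section of the line bundle
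$\ker(\operatorname{Sym}^2M^{[2]}\to(2M)^{[2]})$, whose class is $\ell$. On
$R_x$, this section is the restriction of the quadric to the tangent plane. By
Proposition~\ref{prop:models}(3), the map $H^0(X,\ell)\to H^0(\cO_R(2))$ is
therefore bijective. Finally, $W$ generates $\ell$ and $\ell^2\cdot H^2\ne0$,
so $W\to H^0(X,\ell)$ has rank $3$.

(2) The bundle $\cA|_R$ has rank $3$ and degree $9$, so
$\chi(\cA^\vee|_R(2))=0$. The kernel and cokernel of $\mu$ are $H^0$ and $H^1$
of $\cA^\vee|_R(2)$. Both assertions thus follow if $\mu$ is injective. Suppose
that it is not injective for general $x$. We will show that the general
subschemes $Z\subset S'$ parametrized by the divisor $D=\bigcup_xR_x$ all have
the same class in $\CH_0(S')_\bQ$. By Mumford's theorem \cite{mumford}, the
symplectic form then vanishes on the threefold $D$, which is absurd.

Restrict the universal subscheme of $S'^{[2]}$ to $R$. We get a flat double
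cover $\pi\colon\widetilde C\to R$ and a map $\rho\colon\widetilde C\to S'$,
with $\cU_4^\vee|_R=\pi_*\rho^*\cG$. By \eqref{eq:classes}, we have
$\rho_*[\widetilde C]=C'$ and $\delta'\cdot R=7$. Thus
$\pi_*\cO_{\widetilde C}=\cO_R\oplus\cO_R(-7)$ and
$\omega_{\widetilde C}=\pi^*\cO_R(5)$.

By Lemma~\ref{lemma:lattice}, all members of $|C'|$ are integral. If $\rho$
contracted a component of $\widetilde C$, the other component would map onto
one of the finitely many rational curves in $|C'|$. Then $D$ would be the
divisor of subschemes meeting this curve, which has class $C'\ne2\delta$. So
$\widetilde C$ is integral, and $\rho$ is birational onto its image.

We now use a bundle of Lazarsfeld--Mukai type. Put
$\cN\coloneqq\rho_*\pi^*\cO_R(2)$, and consider the sequence
\[
0\longrightarrow\cK\longrightarrow H^0(\cO_R(2))\otimes\cO_{S'}
\longrightarrow\cN\longrightarrow T_1\longrightarrow0.
\]
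Here $T_1$ has finite length, and $\cK$ is locally free of rank $3$, with
$c_1(\cK)=-C'$ and $H^0(\cK)=0$. The dual $\cK^\vee$ is generically generated
by its sections. Since $V_7^\vee=H^0(S',\cG)$, the kernel of $\mu$ is
$H^0(\cK\otimes\cG)$. So there is a non-zero map $\cK^\vee\to\cG$.

By \eqref{eq:gg}, its image has non-zero effective first Chern class. If the
image had rank one, the same would hold for the cokernel modulo torsion. As
$L'$ is not a sum of two non-zero effective classes, the image has rank two and
the cokernel $T_2$ has finite length. We obtain
\[
0\longrightarrow\cO_{S'}(C'-L')\longrightarrow\cK^\vee\longrightarrow\cG
\longrightarrow T_2\longrightarrow0.
\]
For $Z\in R$, the Grothendieck--Riemann--Roch formula for $\rho$ gives
$\ch_2(\cN)=(2-\frac52)[Z]$ in $\CH_0(S')_\bQ$. Computing
$\ch_2(\cK)=\ch_2(\cK^\vee)$ from both sequences, we find
\[
\tfrac12[Z]+[T_1]+[T_2]=\tfrac12(C'-L')^2+\ch_2(\cG).
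\]
The right-hand side has degree $-2+3=1$. So $T_1=T_2=0$, and $[Z]$ does not
depend on $x$, as claimed.
\end{proof}

\section{The pencil of trivectors}
Let $W$ be as in Proposition~\ref{prop:XW}, and let $R\subset X_W$ be a smooth
rational curve satisfying the conclusions of Proposition~\ref{prop:splitting}.
Put $V_{10}\coloneqq V_7\oplus W$, so that
\[
\bw3V_{10}^\vee=\bw3V_7^\vee\oplus(W^\vee\otimes\bw2V_7^\vee)\oplus
(\bw2W^\vee\otimes V_7^\vee)\oplus\bw3W^\vee.
\]
The first summand contains $\gamma$. The second contains the trivector $\omega$
given by the inclusion $W\subset\g^\vee\subset\bw2V_7^\vee$, namely
$\omega(w,v,v')=w(v,v')$.

On $X_W$, the restriction map $\cU_2\to\bw2\cU_4^\vee$ takes values in the
subbundle $\cA$ of \eqref{eq:AB}. So there is a unique map
$f\colon\cU_2\to\cA$ such that
\begin{equation}\label{eq:f}
\gamma(f(w),u,u')+w(u,u')=0\qquad\text{for }w\in\cU_2,\ u,u'\in\cU_4.
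\end{equation}
Its graph
\[
\cU_6\coloneqq\{v+w\mid w\in\cU_2,\ v\in V_7,\ v\equiv f(w)\bmod\cU_4\}
\]
is a subbundle of rank $6$ of $V_{10}\otimes\cO$. It determines $\cU_4$ and
$\cU_2$, so it embeds $X_W$ in $\Gr(6,V_{10})$. Let $\widetilde R$ be the image
of $R$. On this curve, the quotient bundle $\cQ=V_{10}/\cU_6$ is an extension
\begin{equation}\label{eq:HN}
0\longrightarrow\cO(3)^{\oplus3}\longrightarrow\cQ|_{\widetilde R}
\longrightarrow\cO(2)\longrightarrow0
\end{equation}
of $W/\cU_2$ by $\cA$. In particular, $\widetilde R$ has degree $11$.

\begin{proposition}\label{prop:lift}
There is a unique $\tau\in\bw2W^\vee\otimes V_7^\vee$ such that, for every
$\nu\in\bw3W^\vee$, the trivector
\[
\sigma(W,R,\nu)\coloneqq\gamma+\omega+\tau+\nu
\]
vanishes on $\widetilde R$. The pair $(\sigma(W,R,\nu),\widetilde R)$, up to
linear isomorphism, determines $(W,R,\nu)$ up to the action of $G_2$.
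\end{proposition}
\begin{proof}
The projection of $\cU_6$ to $W$ has rank $2$, so $\nu$ vanishes on $\cU_6$. By
\eqref{eq:f}, the trivector $\gamma+\omega$ vanishes on
$\bw2\cU_4\wedge\cU_6$. Its restriction to $\cU_6$ is therefore a section of
\[
\bw2\cU_2^\vee\otimes\cU_4^\vee\subset\bw3\cU_6^\vee.
\]
The restriction of any $\tau$ lies in the same subbundle. By
Proposition~\ref{prop:splitting}(1), the restriction map
\[
\bw2W^\vee\otimes V_7^\vee\longrightarrow
H^0(R,\bw2\cU_2^\vee\otimes\cU_4^\vee)
\]
is identified with $\mu$, which is bijective. This gives the existence and
uniqueness of $\tau$.

Now let $g\colon V_7\oplus W\to V_7\oplus W_1$ be an isomorphism between the
pairs attached to $(W,R,\nu)$ and $(W_1,R_1,\nu_1)$. The sequence \eqref{eq:HN}
is the Harder--Narasimhan filtration of $\cQ|_{\widetilde R}$, and $V_7$ is the
kernel of the induced map $V_{10}\to H^0(\cO(2))$. So $g$ preserves $V_7$, and
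its restriction to $V_7$ fixes $\gamma$. After multiplying $g$ by a cube root
of unity and applying an element of $G_2$, we may assume that $g$ is the
identity on $V_7$.

For $w\in W$, write $g(w)=v+w_1$. Contracting the two trivectors with $w$ and
$g(w)$ and restricting to $V_7$, we get $w=\gamma(v,-,-)+w_1$. By
\eqref{eq:decomposition}, we have $v=0$ and $w_1=w$. Hence $W=W_1$ and $g$ is
the identity, so $R=R_1$ and $\nu=\nu_1$.
\end{proof}

\begin{proposition}\label{prop:smoothing}
Let $(W,R)$ come from a very general point $(S,x)\in\cF_{\Lambda,1}$, as in
Section~\ref{sec:hilbert}. For all $\nu$ outside a bounded subset of
$\bw3W^\vee$, the trivector $\sigma=\sigma(W,R,\nu)$ defines a smooth
Debarre--Voisin fourfold, and
\[
(X_6^\sigma,H,\widetilde R)\simeq(S_\nu^{[2]},2L_\nu-11\delta,R_{x_\nu})
\]
for some $(S_\nu,L_\nu,x_\nu)\in\cF_{34,1}$.
\end{proposition}
\begin{proof}
Fix $\nu\ne0$. Rescaling $W$ by $\varepsilon$ transforms
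$\sigma(W,R,\varepsilon^{-3}\nu)$ into
\[
\sigma_\varepsilon\coloneqq\gamma+\nu+\varepsilon\omega+\varepsilon^2\tau.
\]
It transforms $\widetilde R$ into the curve $R_\varepsilon$ defined by the
graph of $\varepsilon f$. We study the limit $\varepsilon\to0$.

We claim that $X_6^{\sigma_0}=\CG\times\Gr(2,W)$, embedded by direct sum. Let
$U_6$ be isotropic for $\sigma_0=\gamma+\nu$. Then $U_6\cap V_7$ has dimension
$3$ or $4$.

Suppose it has dimension $3$, and let $p\colon U_6\to V_7$ be the projection.
Then $p^*\gamma=-\nu|_{U_6}$ is a decomposable form with radical $U_6\cap V_7$.
The kernel of $p$ lies both in this radical and in $W$, so it is zero. Thus
$\gamma$ is decomposable on a hyperplane of $V_7$. It then has an isotropic
$5$-space, which is impossible.

So $U_4=U_6\cap V_7$ has dimension $4$, and $U_6$ is the graph of a map from a
plane $U_2\subset W$ to $V_7/U_4$. The vanishing of $\sigma_0$ on
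$\bw2U_4\wedge U_6$ forces this map to be zero, by \eqref{eq:AB}. This proves
the claim set-theoretically.

At the point $U_4\oplus U_2$, the differential of $\sigma_0$ vanishes on
$\Hom(U_2,W/U_2)$. On the other summands of the tangent space, it is the direct
sum of three maps:
\begin{align*}
\Hom(U_4,V_7/U_4)&\longrightarrow\bw3U_4^\vee,\\
\Hom(U_2,V_7/U_4)&\longrightarrow U_2^\vee\otimes\bw2U_4^\vee,\\
\Hom(U_4,W/U_2)&\longrightarrow\bw2U_2^\vee\otimes U_4^\vee.
\end{align*}
The first is onto because $\CG$ is smooth of dimension $8$. The second is
injective by \eqref{eq:AB}. The third is bijective because $\nu\ne0$. So the
differential has rank $14$, the claim holds scheme-theoretically, and the
cokernel of the differential is $\cU_2^\vee\otimes\cB^\vee$. The image of
$\omega$ in this cokernel is the section that defines $X_W$.

Near a point of $X_6^{\sigma_0}$, we can choose coordinates
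$(z,y)\in\bC^{14}\times\bC^{10}$ and a frame in which $\sigma_0=(z,0)$. Then
$\sigma_\varepsilon=(z+\varepsilon a,\varepsilon b)$, where $a$ and $b$ are
holomorphic in $(z,y,\varepsilon)$, and $b(0,y,0)$ defines $X_W$. By
Proposition~\ref{prop:XW}, the equations $z+\varepsilon a=b=0$ define a family
that is smooth over a small disc. For small $\varepsilon$, finitely many such
charts cover $X_6^{\sigma_\varepsilon}$, by compactness. We obtain a smooth
projective family $\cX$ over a disc, with
\[
\cX_\varepsilon=X_6^{\sigma_\varepsilon}\quad(\varepsilon\ne0),\qquad
\cX_0=X_W\simeq S^{[2]}.
\]
Its Pl\"ucker class restricts to $H=2L-11\delta$ on $\cX_0$, by
Proposition~\ref{prop:two}.

The curves $R_\varepsilon\subset\cX_\varepsilon$ deform $R_x$, so $\delta$
remains algebraic. The locus in the deformation space of $S^{[2]}$ where
$\delta$ is algebraic consists of the Hilbert squares of the deformations of
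$S$ \cite[Section~9]{beauville83}. So $\cX_\varepsilon=S_\varepsilon^{[2]}$,
with $S_\varepsilon$ a small deformation of $S$. The primitive class
$L=\frac12(H+11\delta)$ remains algebraic, and it is ample on $S_\varepsilon$
because it is ample on $S$. Finally, $L\cdot R_\varepsilon=0$. So the smooth
curve $R_\varepsilon$ is contracted by the Hilbert--Chow morphism, and is one
of its fibers.
\end{proof}

\section{The universal K3 surface of genus 34}
We need the following Torelli statement. It is proved in
\cite[Section~6]{song}, building on O'Grady's theorem \cite{ogrady} that the
modular map is birational.

\begin{theorem}[O'Grady, Song]\label{thm:torelli}
If $X_6^\sigma$ and $X_6^{\sigma'}$ are smooth fourfolds that are isomorphic as
polarized varieties, then $\sigma$ and $\sigma'$ lie in the same
$\GL(V_{10})$-orbit.
\end{theorem}

We first arrange the pairs $(W,R)$ into a variety. Say that
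$(S,x)\in\cF_{\Lambda,1}$ \emph{corresponds} to $(W,R)$ if $S_W$ is smooth
without lines or conics, and there is an isomorphism
$(S^{[2]},R_x)\simeq(X_W,R)$ matching the classes as in
Proposition~\ref{prop:two}. This is a constructible condition, because
isomorphisms of polarized varieties are parametrized by schemes of finite type.

\begin{lemma}\label{lemma:H}
The pairs $(W,R)$ that correspond to a very general point $(S,x)$ form a single
free $G_2$-orbit, and this orbit determines $(S,x)$.
\end{lemma}
\begin{proof}
Such pairs exist by Proposition~\ref{prop:two}. The classes $H$ and $\ell$
determine $\delta'$ and $L'$, hence the polarized surface $S_W$, and hence $W$
up to $G_2$.

We claim that an automorphism of $X_W$ fixing $L'$ and $\delta'$ is trivial.
The only non-trivial isometry of $\Pic(S')_\bQ$ fixing $L'$ is
$\xi\mapsto\frac19(\xi\cdot L')L'-\xi$, which is not integral since
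$C'\cdot L'=23$. So the automorphism is trivial on the Picard group. It acts by
$\pm1$ on the transcendental lattice, and trivially on its discriminant group
$\bZ/97\bZ$. It is therefore trivial on $H^2$, which proves the claim.

It follows that $R$ is determined once $W$ is chosen. It also follows that the
stabilizer of $W$ in $G_2$ acts trivially on $S_W$. The bundle $\cG|_{S_W}$ is
stable, since its slope is $14$ and its torsion-free quotients have degree at
least $19$. So the stabilizer acts by scalars on $\cG$ and on
$H^0(\cG)=V_7^\vee$, and is trivial.

Conversely, $(X_W,R)$ determines $(S,x)$ and $\delta$. The classes $H$ and
$\ell$ then recover the basis $L,M$ of $\Lambda$.
\end{proof}

Since $G_2$ is connected, we obtain an irreducible $G_2$-variety $\cH$ of pairs
$(W,R)$, with generically free action, such that $\cH/G_2$ is birational to
$\cF_{\Lambda,1}$. We shrink $\cH$ so that the conclusions of
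Proposition~\ref{prop:splitting} hold at all of its points. Let $\cL\to\cH$ be
the total space of the equivariant line bundle with fiber $\bw3W^\vee$. This
bundle descends generically to the quotient, so $\cL/G_2$ is birational to
$\cF_{\Lambda,1}\times\bA^1$.

\begin{proposition}\label{prop:birational}
The construction of Proposition~\ref{prop:smoothing} defines a birational map
\[
\Phi\colon\cL/G_2\dashrightarrow\cF_{34,1}.
\]
\end{proposition}
\begin{proof}
The trivector $\sigma=\sigma(W,R,\nu)$ and the curve $\widetilde R$ vary
algebraically and equivariantly over $\cL$. Consider the points of $\cL$ at
which $(X_6^\sigma,H,\widetilde R)$ is isomorphic to
$(S^{[2]},2L-11\delta,R_x)$ for some $(S,L,x)\in\cF_{34,1}$. They form a
constructible set, which is dense by Proposition~\ref{prop:smoothing}. The
point $(S,L,x)$ is unique when it exists. This defines $\Phi$ on an open set.

Suppose that two points of this open set have the same image. By
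Theorem~\ref{thm:torelli}, we may identify their trivectors by a linear
isomorphism. The two curves then differ by an element of the finite group
$\Aut(X_6^\sigma,H)$. By Proposition~\ref{prop:lift}, the fiber of $\Phi$ has
at most $|\Aut(X_6^\sigma,H)|$ elements. Both varieties are irreducible of
dimension $21$, so $\Phi$ is dominant.

It remains to see that $\Aut(S^{[2]},H)$ is trivial for $(S,L)\in\cF_{34}$ very
general. In this case there is an orthogonal decomposition
\[
\Pic(S^{[2]})=\bZ H\oplus\bZ(L-6\delta)\simeq(22)\oplus(-6).
\]
The odd part $\bZ/11\bZ\oplus\bZ/3\bZ$ of its discriminant group is identified
with that of the transcendental lattice, on which an automorphism acts by a
sign. If the automorphism fixes $H$, it is trivial on $\bZ/11\bZ$, so this sign
is $+1$. It is then trivial on $\bZ/3\bZ$, so it fixes $L-6\delta$. Hence it
acts trivially on $H^2$, and is the identity.
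\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:birational}, $\cF_{34,1}$ is birational to
$\cF_{\Lambda,1}\times\bA^1$, which is rational by
Proposition~\ref{prop:rational}. It dominates $\cF_{34}$. The periods of the
fourfolds $(S^{[2]},2L-11\delta)$ form a $19$-dimensional subset of the divisor
$\cD_{66}$, which is irreducible \cite[Proposition~4.1]{debmacri}. So
$\cF_{34,1}$ dominates $\cD_{66}$ as well.
\end{proof}

\end{document}
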